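\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumerate}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{assumption}[lemma]{Assumption}
\newtheorem{question}[lemma]{Open question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\AQ}{\mathcal A_Q(\R^n)}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\bM}{\mathbf M}
\newcommand{\one}{\mathbf 1}
\newcommand{\q}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\Dir}{Dir}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
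\DeclareMathOperator{\tr}{tr}

\title[The H\"older exponent of $Q$-valued minimizers]{On the H\"older exponent of Dirichlet minimizing $Q$-valued functions in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Dirichlet minimizing $Q$-valued functions from $\R^m$ to $\R^n$ are locally H\"older continuous with exponent $c/Q$, where $c>0$ depends only on $m$ and $n$. Hence the optimal exponent in Almgren's theorem has exact order $1/Q$ in every fixed dimension and codimension. The H\"older seminorm is at most $C(m,n)\sqrt Q$ times the square root of the energy, and this dependence on $Q$ is also \emph{sharp}.

The proof rests on two estimates whose constants do not depend on $Q$: a decay theorem for minimizers with small radial derivative, and a filling inequality for loops in the space of $Q$-points.
\end{abstract}

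\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Almgren \cite{Alm} proved that Dirichlet minimizing $Q$-valued functions are H\"older continuous in the interior of their domain. On planar domains the optimal exponent is $1/Q$. In dimension three and higher, even its order of magnitude as $Q\to\infty$ has remained open. We determine that order: in every fixed dimension and codimension, the optimal exponent lies between $c/Q$ and $1/Q$.

\subsection{Historical overview}

Minimizing $Q$-valued functions are the linear model for area minimizing currents near flat points of multiplicity $Q$. Their H\"older continuity is the first step of the regularity theory. De Lellis and Spadaro \cite[Theorem 0.9]{DS} gave a simpler proof of it, with an exponent depending on $Q$ and on the dimension $m$ of the domain. For $m=2$ they obtain the sharp value $1/Q$ by unrolling the boundary datum into closed curves. For $m\ge3$ they split the datum into functions with fewer values and argue by induction on $Q$, and the exponent deteriorates along the induction. We know of no published lower bound for $m\geq 3$ that is even polynomial in $1/Q$.

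H\"older continuity was later established up to the boundary by Hirsch \cite{Hir}, and for almost minimizers with values in a Hilbert space by Bouafia, De Pauw and Wang \cite{BDW}. For maps that are only stationary, continuity in the plane is due to Lin \cite{Lin}, see also Hirsch and Spolaor \cite{HS}. Lee \cite{Lee} recently proved H\"older continuity of stationary maps in higher dimensions, with an exponent depending on $m$, $n$ and $Q$. These results do not identify the order of the optimal exponent.

\subsection{Definition of minimizers and of the filling area}

We use the notation of \cite{DS}. The space $\AQ$ consists of the measures $\sum_{i=1}^Q\q{a_i}$ with $a_i\in\R^n$, and carries the metric
\[
\cG\Big(\sum_i\q{a_i},\sum_i\q{b_i}\Big)^2=\min_{\pi}\sum_i|a_i-b_{\pi(i)}|^2,
\]
where $\pi$ runs over permutations. The energy of $u=\sum_i\q{u_i}\in W^{1,2}(\Omega,\AQ)$ is $\Dir(u,\Omega)=\int_\Omega|Du|^2$, where $|Du|^2=\sum_i|Du_i|^2$. The map $u$ is \emph{Dir-minimizing} if it has least energy among maps with the same trace. For $n=1$, ordering the values turns a minimizer into $Q$ harmonic functions. We therefore assume throughout that $m,n\ge2$.

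For a compactly supported integral $1$-cycle $Z$ in $\R^n$, let $\Fill(Z)$ be the least mass of an integral $2$-current with boundary $Z$. A loop $\gamma\in W^{1,2}(\mathbb S^1,\AQ)$, cut open at a point, is a sum of $Q$ curves of class $W^{1,2}$ \cite[Proposition 1.2]{DS}. The currents of these curves add up to an integral $1$-cycle $\q\gamma$.

\subsection{Main results of this work}

\begin{main}\label{T:A}
There are $c,C>0$, depending only on $m$ and $n$, such that for every $Q\geq1$ and every Dir-minimizing $u:B_1\subset\R^m\to\AQ$,
\begin{align}
\Dir(u,B_r)&\le C\,r^{m-2+2c/Q}\Dir(u,B_1),&&0<r\le1,\label{E:decay}\\
\cG(u(x),u(x'))&\le C\sqrt Q\,|x-x'|^{c/Q}\Dir(u,B_1)^{1/2},&&x,x'\in B_{1/2}.\label{E:holder}
\end{align}
\end{main}

Both the exponent and the factor $\sqrt Q$ have the optimal order. Indeed, consider
\[
u(x)=\sum_{\zeta^Q=x_1+ix_2}\q\zeta,\qquad\zeta\in\mathbb C\subset\R^n.
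\]
This map is minimizing for $m=2$ (see \cite{Alm,Spa}), hence for every $m$ by Fubini's theorem. Its energy in $B_1$ is at most $C(m)$, and $\cG(u(x),u(0))=\sqrt Q\,|x_1+ix_2|^{1/Q}$. Thus Theorem \ref{T:A} has the following consequence.

\begin{corollary}
Let $\alpha(m,n,Q)$ be the supremum of the exponents $\alpha\le1$ such that all Dir-minimizing maps from domains of $\R^m$ to $\AQ$ are locally $C^{0,\alpha}$. Then
\[
\frac{c(m,n)}Q\le\alpha(m,n,Q)\le\frac1Q .
\]
Moreover, every nonconstant homogeneous minimizer has degree at least $c(m,n)/Q$.
\end{corollary}

Theorem \ref{T:A} follows from a decay criterion in which $Q$ does not appear. We write $\partial_r$ for the radial derivative.

\begin{main}\label{T:B}
There are $\varepsilon>0$ and $\rho_0\in(0,1/2)$, depending only on $m$ and $n$, with the following property. If $u:B_1\to\AQ$ is Dir-minimizing and
\begin{equation}\label{E:small}
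\Big(\int_{B_1\setminus B_{1/2}}\sum_i|\partial_ru_i|\Big)^2\le\varepsilon\Dir(u,B_1),
\end{equation}
then $\rho_0^{2-m}\Dir(u,B_{\rho_0})\le\frac12\Dir(u,B_1)$.
\end{main}

To construct competitors uniformly in $Q$ we prove the following filling inequality.

\begin{main}\label{T:C}
Every $\gamma\in W^{1,2}(\mathbb S^1,\AQ)$ is the trace of a map $f\in W^{1,2}(\mathbb D,\AQ)$ on the unit disc with
\[
\Dir(f,\mathbb D)\le C(n)\Big(\int_{\mathbb S^1}|\gamma'|^2+\Fill(\q\gamma)\Big).
\]
\end{main}

The last term cannot be dropped: the loop of $Q$-th roots has energy $2\pi/Q$, while its best extension has energy $2\pi$.

Our argument gives the order of $\alpha(m,n,Q)$ in $Q$, and not its exact value. In particular it does not decide the following.

\begin{question}
Is $\alpha(3,n,Q)=1/Q$? Can the constant $c$ in Theorem \ref{T:A} be chosen independently of $n$?
\end{question}

\section{Preliminaries}

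\subsection{Basic definitions and notation}

The constant $C$ may change from line to line. It never depends on $Q$, and it depends only on $m$ and $n$ unless we say otherwise. We write $\bM(S)$ and $\|S\|$ for the mass and the mass measure of a current $S$. From the theory of currents \cite[\S4.2]{Fed} we use slicing, the existence of a minimizer for $\Fill(Z)$, and the isoperimetric inequality $\Fill(Z)\le C\bM(Z)^2$. We also use the deformation theorem, in this form: a cycle $Z$ made of edges of a cubic lattice bounds an integer combination of lattice squares of total area at most $C(n)\Fill(Z)$.

\subsubsection{Minimizers}
Let $u$ be Dir-minimizing. We need three known facts.
\begin{enumerate}[(i)]
\item The map $u$ is continuous. Outside a relatively closed set $\Sing(u)$, it is locally a sum of $Q$ harmonic functions, any two of which are identical or nowhere equal \cite[Theorems 0.9 and 0.11]{DS}. The set $\Sing(u)$ is countably $(m-2)$-rectifiable \cite{DMSV}.
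\item For compactly supported smooth $\chi$ on the domain and $Y:\R^n\to\R^n$, the outer variation formula \cite[Proposition 3.1]{DS} reads
\begin{equation}\label{E:outer}
\int\chi\sum_iDu_i:\big(DY(u_i)Du_i\big)=-\int\sum_iY(u_i)\cdot(Du_i\nabla\chi).
\end{equation}
\item The function $\Theta_x(r)=r^{2-m}\Dir(u,B_r(x))$ satisfies, by \cite[Proposition 3.2]{DS},
\begin{equation}\label{E:mono}
\Theta_x(r)-\Theta_x(s)=2\int_{B_r(x)\setminus B_s(x)}|y-x|^{2-m}\sum_i|\partial_ru_i|^2\,dy .
\end{equation}
\end{enumerate}

Along a polygonal path $\Gamma$ that avoids $\Sing(u)$, the map $u$ has $Q$ piecewise smooth \emph{lifts}. We denote the sum of their currents by $u_\#\Gamma$.

By (i), almost every translate $\Pi$ of a closed parallelogram, within the domain, meets $\Sing(u)$ in a countable compact set disjoint from $\partial\Pi$, and has $\int_\Pi|Du|^2<\infty$. Pushing forward by the sheets then gives an integral current $u_\#\Pi$ with
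\begin{equation}\label{E:push}
\partial(u_\#\Pi)=u_\#\partial\Pi,\qquad
\|u_\#\Pi\|(X)\le\int_\Pi\sum_i\one_X(u_i)\,Ju_i
\end{equation}
for Borel $X\subset\R^n$. Here $Ju_i=\sum_{j<k}|du_i^j\wedge du_i^k|\le C|Du_i|^2$. The first identity is Stokes' theorem for the forms $\sum_iu_i^*\beta$, where $\beta$ is a smooth $1$-form. These forms are in $L^2$, their differentials are in $L^1$, and a countable compact subset of the plane has zero capacity.

\subsubsection{Matchings}
A \emph{matching} from $T$ to $T'$ in $\AQ$ is an unordered list $M$ of $Q$ ordered pairs $(a_i,b_i)$ with $T=\sum_i\q{a_i}$ and $T'=\sum_i\q{b_i}$. We identify it with the path $t\mapsto\sum_i\q{(1-t)a_i+tb_i}$ on $[0,1]$. We put $|M|^2=\sum_i|a_i-b_i|^2$, and write $\q M$ for the sum of the oriented segments from $a_i$ to $b_i$.

\subsubsection{Width}
The next notion measures how close a set is to a line with a locally prescribed direction.

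\begin{definition}
A \emph{direction system} is an at most countable family of disjoint open cubes $R\subset\R^n$, each with a unit vector $\nu_R$. Put $v_R(y)=y\cdot\nu_R$ and $w_R(y)=y-v_R(y)\nu_R$. The \emph{width} of a compact set $X$ of diameter $D$ is
\[
\omega(X)=\min\Big\{D,\ \diam w_R(X)+\frac{D^2}{\dist(X,\partial R)}\Big\}
\]
if $X$ lies in a cube $R$ of the system, and $\omega(X)=D$ otherwise. The width of a map is the width of its image.
\end{definition}

The width is monotone under inclusion, and $\diam w_R(X)\le\omega(X)$ if $X\subset R$. If $Z$ is a closed curve of length $L$ in the convex hull of $X$, then
\begin{equation}\label{E:thin}
\Fill(Z)\le L\,\omega(X).
\end{equation}
When $\omega(X)=D$ this follows by coning. Otherwise, use the affine homotopy to the orthogonal projection onto a line through a point of $X$ with direction $\nu_R$; a cycle contained in a line vanishes.

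\subsection{Outline of the proofs}

By \eqref{E:mono} and the Cauchy--Schwarz inequality, either $\Theta_0$ drops by a fraction $c/Q$ between the radii $1$ and $1/2$, or \eqref{E:small} holds. This is the only point at which $Q$ enters the energy decay.

Under \eqref{E:small} we push the energy forward to the target. The result is a positive semidefinite matrix-valued measure on $\R^n$ with small divergence. In Section \ref{S:structure} we show that it is almost one-dimensional on a suitable family of cubes. Consequently, the lifts of a generic lattice in the domain have small width. We also show that the lifts of the lattice loops have small filling area.

If all values lay on one line, we could order them and obtain $Q$ single-valued functions. In our situation they lie near many lines, the sheets move at very different scales, and their number is unbounded. Section \ref{S:sort} shows that the values on the lattice can still be arranged into single-valued functions with almost no increase of energy. Theorem \ref{T:C}, proved in Section \ref{S:fill}, allows us to glue the harmonic replacement of these functions to $u$. In Section \ref{S:decay} we conclude that the energy of $u$ decays like that of a harmonic function.

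Several techniques come from earlier work. Testing a positive tensor with a Brenier potential is Serre's method \cite{Ser}. Planar projections of such tensors were used for the anisotropic Michael--Simon inequality by De Philippis and Pigati \cite{DP}, following Almgren, and by Firester and Tsiamis \cite{FT}; see \cite{DGPR} for related mass bounds on thin sets. The change of variables in Lemma \ref{L:MA} is Lewy's, as used by Nitsche \cite{Nit}. The selection of balls in Proposition \ref{P:loops} follows Wenger's proof of Gromov's filling inequality \cite{Wen}. The extension over skeleta in Section \ref{S:decay} is that of Hardt and Lin \cite{HL} and Luckhaus \cite{Luc}.

\section{Reduction of the H\"older estimate to the decay criterion}

\begin{proof}[Proof of Theorem \ref{T:A}, assuming Theorem \ref{T:B}]
By \eqref{E:mono}, the left side of \eqref{E:small} is at most $CQ(\Theta_0(1)-\Theta_0(1/2))$. Whether or not \eqref{E:small} holds, we get
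\[
\Theta_0(\rho_0)\le\max\Big\{\frac12,\,1-\frac{\varepsilon}{CQ}\Big\}\Theta_0(1)\le\rho_0^{2c/Q}\,\Theta_0(1)
\]
for some $c=c(m,n)\in(0,1)$. Rescaling, iteration and monotonicity give \eqref{E:decay}.

Normalize $\Dir(u,B_1)=1$ and put $\alpha=c/Q$. Then $\Theta_x(r)\le Cr^{2\alpha}$ for $x\in B_{1/2}$ and $r\le1/2$. Integrating along rays and using \eqref{E:mono}, we find for $s<r$ that
\[
\int_{\mathbb S^{m-1}}\cG\big(u(x+r\xi),u(x+s\xi)\big)^2d\xi\le\tfrac12\log(r/s)\,\Theta_x(r).
\]
Apply this to consecutive radii $re^{-jQ}$, $j\geq0$. Since $u$ is continuous at $x$,
\[
\big\|\cG(u(x+r\,\cdot),u(x))\big\|_{L^2(\mathbb S^{m-1})}\le C\sqrt Q\,r^\alpha\sum_{j\geq0}e^{-cj}\le C\sqrt Q\,r^\alpha .
\]
If $r=|x-x'|\le1/4$, averaging the triangle inequality over $B_r(x)\subset B_{2r}(x')$ gives \eqref{E:holder}. The general case follows by dividing the segment from $x$ to $x'$ into four parts.
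\end{proof}

\section{The filling inequality}\label{S:fill}

In this section constants depend only on $n$. A matching from a $Q$-point to itself is called \emph{closed}, and a pair $(a,a)$ is called \emph{parked}.

Given a closed matching $M$, choose a permutation $\pi$ with $b_i=a_{\pi(i)}$, and arbitrary points $a_i'$. The passage from $M$ to the closed matching $M'$ with pairs $(a_i',a'_{\pi(i)})$ is a \emph{slide}, of \emph{cost} $\sum_i|a_i-a_i'|^2$. The affine homotopy from $M$ to $M'$ is a Lipschitz $Q$-valued map on $\mathbb S^1\times[0,1]$. Its energy, as well as $|M'|^2$ and $\Fill(\q M-\q{M'})$, is at most
\[
C\Big(|M|^2+\sum_i|a_i-a_i'|^2\Big).
\]
The loop $M$ does not depend on $\pi$, so $\pi$ may be chosen anew before each slide.

\begin{proof}[Proof of Theorem \ref{T:C}]
Put $\Phi=\int|\gamma'|^2+\Fill(\q\gamma)$, and assume $\Phi>0$. Interpolate affinely between each of the $Q$ curves of $\gamma$ and its chord. This homotopy has energy at most $C\Phi$, and ends at a closed matching $M$ with
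\begin{equation}\label{E:Phi}
|M|^2+\Fill(\q M)\le C\Phi .
\end{equation}
It suffices to park all pairs by a bounded number of slides of cost at most $C\Phi$. The homotopies can then be placed on concentric annuli, with a constant map in the middle.

\emph{Step 1: reserving parked pairs.}
Divide each cycle of $\pi$ of length at least two into blocks of two or three consecutive indices. Each fixed point is also a block. Let $\sigma=(\Phi/Q)^{1/2}$. Slide all points of the $j$-th block to a point $q_j\in\sigma\Z^n$ nearest to its first point, for $j=1,\dots,N$. The cost is at most $C\Phi$, so the new matching, still called $M$, satisfies \eqref{E:Phi}. Each block now contains a parked pair $(q_j,q_j)$. We \emph{reserve} one such pair per block.

\emph{Step 2: a formal triangulation.}
We work with formal integer sums of pairs, subject to $(a,a)=0$ and $(b,a)=-(a,b)$. A \emph{triangle} is a triple $\tau=(a,b,c)$, possibly collinear. We put $\partial\tau=(a,b)+(b,c)+(c,a)$, and denote its diameter by $d_\tau$ and its first vertex by $y_\tau$. We claim that there is a finite list of triangles with $d_\tau>0$ such that
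\begin{equation}\label{E:triang}
\sum_{(a,b)\in M}(a,b)=\sum_\tau\partial\tau,\qquad\sum_\tau d_\tau^2\le C\Phi .
\end{equation}

Join the points of each pair $(a,b)$ by a lattice path of length at most $\sqrt n|a-b|$. Repeated bisection of this path writes the formal difference between the pair and the path as the boundary of triangles with $\sum d_\tau^2\le C|a-b|^2$. The paths add up to a lattice cycle of filling area at most $C\Phi$. By the deformation theorem it bounds lattice squares of total area at most $C\Phi$. Cutting each square into two triangles proves \eqref{E:triang}.

\emph{Step 3: choice of a scale.}
There may be far more triangles than reserved pairs. We will coarsen the triangulation at a variable scale that balances their numbers. Let $\Lambda=\Lambda(n)\ge1$ be fixed below. Choose $(s_1,\dots,s_N)\in(0,\infty)^N$ minimizing
\[
\frac12\sum_js_j^2-\frac\Phi N\sum_j\log s_j-\Lambda\sum_\tau d_\tau^2\log s(y_\tau),
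\qquad s(y):=\min_j\big(s_j+|y-q_j|\big).
\]
This functional is convex and tends to $+\infty$ at the boundary and at infinity. At a minimum, zero belongs to its subdifferential. Hence for each $\tau$ there is a probability vector $(p_{\tau j})_j$, supported on the indices with $s(y_\tau)=s_j+|y_\tau-q_j|$, such that
\[
s_j=\frac\Phi{Ns_j}+\Lambda\sum_\tau p_{\tau j}\frac{d_\tau^2}{s(y_\tau)}\qquad\text{for all }j.
\]
Since $s_j\le s(y_\tau)$ whenever $p_{\tau j}>0$, multiplying and dividing by $s_j$ gives
\begin{equation}\label{E:KKT}
\sum_js_j^2\le C\Lambda\Phi,\qquad
\sum_\tau p_{\tau j}\frac{d_\tau^2}{s(y_\tau)^2}\le\frac1\Lambda\quad\text{for all }j.
\end{equation}

\emph{Step 4: coarsening.}
The function $s$ is $1$-Lipschitz and has a positive infimum. Take a maximal family of points $z_a$ for which the balls $B_{s(z_a)/100}(z_a)$ are disjoint. Every $y$ is within $s(y)/40$ of some $z_a$. Assign each triangle $\tau$ to a \emph{group} $a$ with $|y_\tau-z_a|\le s(y_\tau)/40$, and put
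\[
\mu_a=\sum_{\tau\text{ in group }a}\frac{d_\tau^2}{s(y_\tau)^2}.
\]

Let $\vartheta_a$ be independent random variables, uniform in $[0,1]$. Let $\ell(y)$ be the point $z_a$ that minimizes
\[
f_a(y)=|y-z_a|+\vartheta_as(z_a)/100 .
\]
It is almost surely unique at the finitely many points we use, and $|\ell(y)-y|\le s(y)/10$. We \emph{retain} $\tau$ if $d_\tau>s(y_\tau)/10$, or if $\ell$ takes three distinct values on its vertices. If $\tau$ is not retained, then $\partial\ell(\tau)=0$.

The probability of retaining $\tau$ is at most $Cd_\tau^2/s(y_\tau)^2$. To see this, we may assume $d_\tau\le s(y_\tau)/10$. Only the points $z_b$ within $s(y_\tau)/4$ of $y_\tau$ can then be values of $\ell$ on $\tau$. There are at most $C$ of them, and $s(z_b)\geq s(y_\tau)/2$ for each. If three occur, the three corresponding numbers $f_b(y_\tau)$ differ by at most $2d_\tau$. Independence gives the stated probability.

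Thus the number $N_a$ of retained triangles in group $a$ satisfies $\E N_a\le C\mu_a$. It depends only on the $\vartheta_b$ with $|z_b-z_a|\le s(z_a)/2$, so it shares variables with at most $C$ other groups. We use the Lov\'asz local lemma \cite{EL}: finitely many events of probability at most $p$, each independent of the family of all but $d\ge1$ of the others, can be avoided simultaneously if $4pd\le1$. Together with Markov's inequality, it gives a realization with
\begin{equation}\label{E:LLL}
N_a\le C_1\mu_a\qquad\text{for all }a,
\end{equation}
where $C_1=C_1(n)\geq1$ does not depend on $\Lambda$. Fix this realization, and set $\Lambda=3C_1$.

\emph{Step 5: cancellation.}
Call $j$ a neighbor of the group $a$ if $|q_j-z_a|\le2s(z_a)$. This holds whenever $p_{\tau j}>0$ for some $\tau$ in the group. By \eqref{E:KKT} and \eqref{E:LLL}, every set $\mathcal I$ of groups satisfies
\[
3\sum_{a\in\mathcal I}N_a\le\Lambda\sum_j\ \sum_{\tau\text{ in a group of }\mathcal I}p_{\tau j}\frac{d_\tau^2}{s(y_\tau)^2}\le\#\{\text{neighbors of groups in }\mathcal I\}.
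\]
By Hall's marriage theorem we can give each retained triangle three reserved pairs that are neighbors of its group, using no pair twice. We now make three slides.

In the first, we treat the reserved pairs as fixed points of $\pi$. We move the three pairs given to $\tau$ to the point $\ell(y_\tau)$, and replace each unreserved pair $(a,b)$ by $(\ell(a),\ell(b))$. In the second, we treat the three pairs given to $\tau$ as a $3$-cycle of $\pi$, and open them into the three sides of $-\partial\ell(\tau)$. By \eqref{E:triang}--\eqref{E:LLL}, these slides cost at most
\[
C\Big(\sum_js_j^2+\sum_aN_as(z_a)^2+\sum_\tau d_\tau^2\Big)\le C\Phi .
\]

Applying $\ell$ to the identity in \eqref{E:triang} shows that the formal sum of the resulting pairs is zero. Hence the pairs that are not parked can be grouped into couples $(a,b),(b,a)$. In the third slide we treat each couple as a $2$-cycle and move $b$ to $a$. The cost is at most $C\Phi$, and all pairs are now parked.
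\end{proof}

\section{Sorting configurations of small width}\label{S:sort}

Let $G$ be a finite connected graph with oriented edges. Suppose that a direction system is given, and that $T_x\in\AQ$ is given at each vertex $x$. A \emph{labeling} $W$ consists of maps $W_1,\dots,W_Q$ from the vertices to $\R^n$ with $\sum_i\q{W_i(x)}=T_x$. On an edge $e=(x,x')$ it induces the matching $W_e$ with pairs $(W_i(x),W_i(x'))$. Put $\mathcal E(W)=\sum_e|W_e|^2$.

Suppose also that each edge $e=(x,x')$ carries a matching $M_e$ from $T_x$ to $T_{x'}$, and let $E_0>0$. A labeling $W$ is \emph{$t$-admissible} if
\[
\mathcal E(W)\le E_0,\qquad\sum_i\omega(W_i)^2\le t^2,\qquad\Fill(\q{W_e}-\q{M_e})\le t\quad\text{for all }e.
\]

\begin{proposition}[Sorting]\label{P:sort}
For every $\theta>0$ there is $\delta=\delta(G,n,E_0,\theta)>0$ with the following property. Assume that a $\delta$-admissible labeling exists and that
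\begin{equation}\label{E:M}
|M_e|^2\le E_0,\qquad\sum_{(a,b)\in M_e}\omega(\{a,b\})^2\le\delta^2\qquad\text{for all }e.
\end{equation}
Then there is a labeling $W$ such that, for all $e$,
\begin{equation}\label{E:sorted}
|W_e|^2\le|M_e|^2+\theta,\qquad\Fill(\q{W_e}-\q{M_e})\le\theta .
\end{equation}
\end{proposition}

We obtain it by iterating the next lemma.

\begin{lemma}\label{L:step}
There are $\kappa,t_0>0$ and $C_2\ge1$, depending only on $G,n,E_0,\theta$, with the following property. If \eqref{E:M} holds, $\delta\le t\le t_0$ and $W$ is $t$-admissible, then either $|W_e|^2\le|M_e|^2+\theta$ for all $e$, or there is a $C_2t$-admissible $W'$ with $\mathcal E(W')\le\mathcal E(W)-\kappa^7$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{P:sort}]
The second alternative can occur at most $K=\lceil E_0\kappa^{-7}\rceil$ times in succession. Take $\delta=C_2^{-K}\min\{t_0,\theta\}$.
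\end{proof}

\begin{proof}[Proof of Lemma \ref{L:step}]
Here $C$ may depend on $G,n,E_0$. We first choose $\kappa\le1/100$ small, then $t_0$ small in terms of $\kappa$. We put $\eta=t/\kappa^2$, and assume in particular that $\eta<\kappa^2$. Let $D_i$ be the diameter of the image of $W_i$. Since $G$ is connected, $\sum_iD_i^2\le C$. We omit the subscript of $v_R$ and $w_R$ when the cube is clear.

\emph{Step 1: exchanging crossed sheets.}
For $i\ne k$ let $X_{ik}$ be the union of the images of $W_i$ and $W_k$, and $D_{ik}$ its diameter. We call $\{i,k\}$ \emph{crossed} if $D_{ik}>0$,
\begin{equation}\label{E:cross1}
\omega(X_{ik})\le\eta\kappa^{-2}D_{ik},
\end{equation}
and, on some edge $(x,x')$,
\begin{equation}\label{E:cross2}
v\big(W_i(x)-W_k(x)\big)\;v\big(W_i(x')-W_k(x')\big)\le-\kappa^5D_{ik}^2 .
\end{equation}
Note that \eqref{E:cross1} forces $X_{ik}$ to lie in a cube of the system.

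For a crossed pair, relabel its two points at each vertex so that $v(W_i)\le v(W_k)$. The $v$-part of the energy does not increase on any edge, and it drops by at least $2\kappa^5D_{ik}^2$ on the edge in \eqref{E:cross2}. The $w$-part increases by at most $C\eta^2\kappa^{-4}D_{ik}^2$. For small $t_0$ the net decrease is at least $\kappa^5D_{ik}^2$. The two new maps have width at most $\eta\kappa^{-2}D_{ik}$. By \eqref{E:thin}, each $\q{W_e}$ changes by a cycle of filling area at most $C\eta\kappa^{-2}D_{ik}^2$.

Select disjoint crossed pairs successively, always taking one of largest diameter, until none is available. Let $\Xi$ be the sum of their squared diameters. Relabeling all of them lowers the energy by at least $\kappa^5\Xi$. Hence $\Xi\le E_0\kappa^{-5}$, and the new labeling is $C_2t$-admissible for a suitable $C_2$. If $\Xi\geq\kappa^2$, the second alternative holds. We assume from now on that $\Xi<\kappa^2$, and prove the first.

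Let $\hat D_i$ be the diameter of the selected pair containing $i$, or $0$ if there is none. By the selection rule,
\begin{equation}\label{E:greedy}
\max\{\hat D_i,\hat D_k\}\ge D_{ik}\qquad\text{for every crossed pair }\{i,k\}.
\end{equation}

\emph{Step 2: counting functions.}
Fix an edge $e$. Write the pairs of $W_e$ as $(a_i,b_i)$, and index those of $M_e$ as $(a_i,b_i')$. Set
\[
l_i=|a_i-b_i'|,\qquad r_i=\kappa(D_i+l_i)+\hat D_i+\omega(W_i)/\eta .
\]
Then $\sum_ir_i^2\le C\kappa^2$, and so
\begin{equation}\label{E:ri}
\sum_ir_i(D_i+l_i)\le C\kappa .
\end{equation}
We say that $i$ is \emph{active} at scale $r$ if $r_i<r$.

For $r>0$ and $y$ in a cube $R$, consider the disc
\[
\Delta(y,r)=\{z:\ v(z)=v(y),\ |w(z-y)|<\eta r\},
\]
and let $\beta_r$ be its $(n-1)$-dimensional volume. Let $I=I(y,r)$ be the set of active $i$ with $a_i\in R$ and $|w(a_i-y)|<\eta r$. Define
\begin{align*}
N(y,r)&=\#\{i\in I:\ v(a_i)\le v(y)-(1+\kappa)r,\ \ v(b_i)>v(y)+\kappa r\},\\
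N'(y,r)&=\#\{i\in I:\ v(a_i)\le v(y)-r,\ \ v(b_i')>v(y)\},\\
f(y,r)&=\#\{i\in I:\ v(b_i)>v(y)\}-\#\{i\in I:\ v(b_i')>v(y)\}.
\end{align*}
Extend these functions by zero outside the cubes, and put $Y_r=\{y:N(y,r)>0\}$.

Suppose that $i$ is active, $a_i\in R$ and $v(b_i-a_i)>r$. Then $\omega(W_i)<\eta r<D_i$, so the image of $W_i$ lies in $R$, and
\begin{equation}\label{E:long}
r<D_i<r/\kappa,\qquad\dist(a_i,\partial R)\ge r/\eta .
\end{equation}
If $i$ is counted by $N(y,r)$, then also $|a_i-y|\le2r/\kappa$. Therefore
\begin{equation}\label{E:deep}
B_{r/(2\eta)}(y)\subset R\qquad\text{for }y\in Y_r\cap R.
\end{equation}

\emph{Step 3: a long segment overtakes no active sheet.}
Let $y\in Y_r\cap R$. We claim that no active $k$ satisfies
\begin{equation}\label{E:forbidden}
|w(a_k-y)|\le3\eta r,\qquad v(a_k)>v(y)-r,\qquad v(b_k)\le v(y)+\kappa r/2 .
\end{equation}
Suppose that $k$ does, and let $i$ be counted by $N(y,r)$. Since $D_k<r/\kappa$, we have $|a_k-y|\le2r/\kappa$. Thus $X_{ik}\subset B_{3r/\kappa}(y)$ and $r<D_{ik}\le6r/\kappa$. By \eqref{E:deep}, $X_{ik}$ lies in $R$ at distance at least $r/(4\eta)$ from $\partial R$. Both $W_i$ and $W_k$ have width less than $\eta r$, so $\diam w(X_{ik})\le6\eta r$. It follows that
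\[
\omega(X_{ik})\le(6+24/\kappa)\eta D_{ik}\le\eta\kappa^{-2}D_{ik}.
\]
Moreover $v(a_i-a_k)\,v(b_i-b_k)\le-\kappa^2r^2/2\le-\kappa^5D_{ik}^2$. So $\{i,k\}$ is crossed. This contradicts \eqref{E:greedy}, because $\hat D_i,\hat D_k<r$.

The claim has two consequences. First, for $y\in Y_r$, every $i\in I$ with $v(a_i)>v(y)-r$ has $v(b_i)>v(y)$. If there are $p$ such indices, the first term of $f$ is at least $N+p$ and the second is at most $N'+p$. Hence
\begin{equation}\label{E:count}
N(\cdot,r)\le N'(\cdot,r)+|f(\cdot,r)|\,\one_{Y_r}.
\end{equation}

Second, let $K_r$ be the union of the closures of the discs $\Delta(y,r)$ with $y\in Y_r$. Then
\begin{equation}\label{E:overlap}
K_r\cap K_{r'}=\varnothing\qquad\text{if }r'\le\kappa^3r .
\end{equation}
Indeed, suppose that the closures of $\Delta(y,r)$ and $\Delta(y',r')$ meet, with $y\in Y_r$ and $y'\in Y_{r'}$. By \eqref{E:deep} they lie in the same cube, so $v(y)=v(y')$. An index $k$ counted by $N(y',r')$ is active at scale $r$ and has $|w(a_k-y)|\le3\eta r$. Both $v(a_k)$ and $v(b_k)$ are within $r'/\kappa\le\kappa^2r$ of $v(y)$. So $k$ satisfies \eqref{E:forbidden}, which is impossible.

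\emph{Step 4: the error term.}
If $a_i$ and $b_i$ lie in one cube $R$, let $\sigma_i$ be the path from $a_i$ to $b_i$ made of a segment parallel to $\nu_R$ followed by one orthogonal to it. Otherwise let $\sigma_i$ be the straight segment. Define $\sigma_i'$ from $a_i$ to $b_i'$ in the same way. Admissibility, \eqref{E:M} and the Cauchy--Schwarz inequality give an integral current $S$ with $\partial S=\sum_i(\sigma_i-\sigma_i')$ and
\[
\bM(S)\le t+\sum_i\big(D_i\,\omega(W_i)+l_i\,\omega(\{a_i,b_i'\})\big)\le Ct .
\]

Write $Z\cdot\Delta$ for the signed number of crossings of a polygonal chain $Z$ through $\Delta=\Delta(y,r)$, counted positively in the direction $\nu_R$. For almost every $y\in Y_r\cap R$ and every active $i$,
\[
\sigma_i\cdot\Delta=\one_I(i)\big(\one_{\{v(b_i)>v(y)\}}-\one_{\{v(a_i)>v(y)\}}\big).
\]
Indeed, if $|a_i-y|\le2r/\kappa$, then both endpoints lie in $R$ by \eqref{E:deep} and the formula is clear. Otherwise both sides vanish. The same holds for $\sigma_i'$. Therefore
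\begin{equation}\label{E:flux}
f(y,r)=\partial S\cdot\Delta-\sum_{i:\,r_i\ge r}(\sigma_i-\sigma_i')\cdot\Delta .
\end{equation}
For any polygonal path $\sigma$, the integral of $|\sigma\cdot\Delta(y,r)|$ over $Y_r$ is at most $\beta_r$ times its length, because each disc stays in its own cube.

To estimate the first term of \eqref{E:flux}, fix $R$ and use its direction for discs with arbitrary centers. For a test function $\psi$ put $\Psi(z)=\int_{\Delta(z,r)}\psi\,d\cH^{n-1}$. Then
\[
\int\psi(y)\,\partial S\cdot\Delta(y,r)\,dy=\partial S(\Psi\,dv)=S(d\Psi\wedge dv).
\]
The divergence theorem gives $|d\Psi\wedge dv|(z)\le\int_{\partial\Delta(z,r)}|\psi|\,d\cH^{n-2}$. We obtain an inequality between measures in the variable $y$, which on $Y_r\cap R$ reads
\begin{align*}
\int_{Y_r\cap R}|\partial S\cdot\Delta(y,r)|\,dy
&\le\int\cH^{n-2}\big(Y_r\cap R\cap\partial\Delta(z,r)\big)\,d\|S\|(z)\\
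&\le\frac{(n-1)\beta_r}{\eta r}\,\|S\|(K_r\cap R).
\end{align*}
Sum over $R$ and integrate in $r$. By \eqref{E:overlap}, $\int_0^\infty\one_{K_r}\,dr/r\le3\log(1/\kappa)$ everywhere. With \eqref{E:ri}, this yields
\begin{equation}\label{E:error}
\int_0^\infty\frac1{\beta_r}\int_{Y_r}|f|\,dy\,dr\le C\frac t\eta\log\frac1\kappa+C\sum_ir_i(D_i+l_i)\le C\kappa .
\end{equation}

\emph{Step 5: conclusion.}
If $a_i$ lies in a cube $R$, put $\lambda_i=v_R(b_i-a_i)$ and $\lambda_i'=v_R(b_i'-a_i)$. Otherwise put $\lambda_i=\lambda_i'=0$. The conditions for an index to be counted by $N(y,r)$ describe a cylinder of points $y$, which lies inside $R$ by \eqref{E:long}. Hence
\[
\frac1{\beta_r}\int N\,dy=\sum_{i:\,r_i<r}\big(\lambda_i-(1+2\kappa)r\big)_+,\qquad
\frac1{\beta_r}\int N'\,dy\le\sum_i(\lambda_i'-r)_+ .
\]
Integrate in $r$, and use \eqref{E:count}, \eqref{E:error} and \eqref{E:ri}. We get
\[
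\frac1{2(1+2\kappa)}\sum_i(\lambda_i)_+^2\le\frac12\sum_i(\lambda_i')_+^2+C\kappa .
\]
Reversing all the vectors $\nu_R$ changes neither the widths nor the crossed pairs, and gives the same inequality for the negative parts. Finally, $|a_i-b_i|^2\le\lambda_i^2+\omega(W_i)^2$ and $|\lambda_i'|\le l_i$. Therefore $|W_e|^2\le|M_e|^2+C\kappa+t^2$. For small $\kappa$ and $t_0$ this is the first alternative.
\end{proof}

\section{Minimizers with small radial derivative}\label{S:structure}

It is convenient to work on a larger ball.

\begin{assumption}\label{A:u}
Let $\bar r=10\sqrt m$ and $\Omega=B_{\bar r}$. The map $u:B_{2\bar r}\to\AQ$ is Dir-minimizing, with $\Dir(u,B_{2\bar r})=1$. We put
\[
F=\int_{B_{2\bar r}\setminus\Omega}\sum_i|\partial_ru_i| .
\]
\end{assumption}

For Borel $X\subset\R^n$ define
\[
A(X)=\int_\Omega\sum_i\one_X(u_i)\,Du_iDu_i^{T},\qquad
J(X)=\int_\Omega\sum_i\one_X(u_i)\,Ju_i .
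\]
The $n\times n$ matrices $A(X)$ are positive semidefinite, and $\tr A(\R^n)\le1$. Fix a radial cutoff $\chi\geq0$ with compact support in $B_{2\bar r}$, equal to $1$ on $\Omega$, and with $|\nabla\chi|\le1$. If $\psi$ is smooth and convex near the values of $u$ on the support of $\chi$, then \eqref{E:outer} gives
\begin{equation}\label{E:convex}
\int D^2\psi:dA\le F\sup|\nabla\psi| .
\end{equation}

\subsection{The energy is almost one-dimensional in the target}

\begin{lemma}\label{L:MA}
Let $\phi$ be smooth and convex on $B_d(y)\subset\R^2$, and suppose that $H=D^2\phi$ has determinant $1$. Then $P=H(\mathrm{Id}+H)^{-1}$ satisfies $0\le P\le H$ and $\tr P=1$. Its derivative at $y$ in any unit direction has operator norm at most $2/d$.
\end{lemma}

\begin{proof}
Let $\lambda\ge1$ and $1/\lambda$ be the eigenvalues of $H$. The first assertions are immediate. The map $\zeta=\mathrm{id}+\nabla\phi$ is a diffeomorphism onto its image and does not decrease distances. So its image contains the disc of radius $d$ about $\zeta(y)$.

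As a function of $\zeta$, the map $\mathrm{id}-\nabla\phi$ has differential
\[
N=(\mathrm{Id}-H)(\mathrm{Id}+H)^{-1}=\mathrm{Id}-2P .
\]
This matrix is symmetric and trace free, so the map is antiholomorphic. Hence $\vartheta=N_{11}-iN_{12}$ is holomorphic in $\zeta$, and $|\vartheta|=(\lambda-1)/(\lambda+1)<1$. At $\zeta(y)$, the Schwarz--Pick lemma gives
\[
|\vartheta'|\le\frac{1-|\vartheta|^2}d=\frac{4\lambda}{(1+\lambda)^2d}.
\]
Since $D\zeta$ has operator norm $1+\lambda$, the directional derivatives of $N$ at $y$ have operator norm at most $4/d$.
\end{proof}

\begin{lemma}\label{L:stress}
Let $X_k\subset\R^n$ be at most countably many disjoint Borel sets with $\diam X_k\le d_k$, where $d_k>0$ and $\Sigma^2:=\sum_kd_k^2<\infty$. Then
\begin{equation}\label{E:J}
J\Big(\bigcup_kX_k\Big)\le CF\Sigma .
\end{equation}
If $\nu_k$ is a unit eigenvector for the largest eigenvalue of $A(X_k)$, then for every $L\ge1$,
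\begin{equation}\label{E:perp}
\sum_k\big(\tr A(X_k)-\nu_k\cdot A(X_k)\nu_k\big)\le C\Big(LF\Sigma+\frac1L\Big).
\end{equation}
\end{lemma}

\begin{proof}
We may assume that the family is finite and pick $y_k\in X_k$. Let $\mathbf p$ be the projection onto a coordinate $2$-plane. Let $V$ be the union of the discs $B_{2Ld_k}(\mathbf py_k)$ in that plane. Take an open disc $B$ containing $\overline V$ and the projections of the values of $u$ on the support of $\chi$. Choose a smooth $f>0$ on $\overline B$ with $f=1$ on $V$ and $\int_Bf\le2|V|$.

By the theorems of Brenier \cite{Bre} and Caffarelli \cite{Caf}, there is a smooth convex $\phi$ on $B$ with $\det D^2\phi=f$, whose gradient maps $B$ into the centered disc of area $\int_Bf$. In particular $|\nabla\phi|\le CL\Sigma$. With $A_{\mathbf p}=\mathbf pA\mathbf p^T$, inequality \eqref{E:convex} gives
\begin{equation}\label{E:test}
\sum_k\int_{X_k}(D^2\phi\circ\mathbf p):dA_{\mathbf p}\le CLF\Sigma .
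\end{equation}
For positive semidefinite $2\times2$ matrices, $H:H'\ge2\sqrt{\det H\det H'}$. Apply this with $H=D^2\phi(\mathbf pu_i)$ and $H'=\mathbf pDu_i(\mathbf pDu_i)^T$. Taking $L=1$ and summing over $\mathbf p$ proves \eqref{E:J}.

By Lemma \ref{L:MA}, $D^2\phi\ge P(\mathbf py_k)-(2/L)\mathrm{Id}$ on $\mathbf p(X_k)$. Since $P(\mathbf py_k)\geq0$ has trace one, \eqref{E:test} implies
\[
\sum_k\lambda_{\min}\big(A_{\mathbf p}(X_k)\big)\le CLF\Sigma+2/L .
\]
Now let $A_0\geq0$ be an $n\times n$ matrix with largest eigenvalue $\lambda_1$. The sum of its principal $2\times2$ minors is the second elementary symmetric function of its eigenvalues. Hence
\[
\frac{\tr A_0}n(\tr A_0-\lambda_1)\le\sum_{\mathbf p}\det(\mathbf pA_0\mathbf p^T)\le\tr A_0\sum_{\mathbf p}\lambda_{\min}(\mathbf pA_0\mathbf p^T).
\]
Taking $A_0=A(X_k)$ proves \eqref{E:perp}.
\end{proof}

\subsection{Lifts of a random path have small width}

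Fix $h\in(0,1]$. From now on $g$ is the random rigid motion
\[
g(x)=O(x+z),
\]
where $O$ is uniform in $SO(m)$, $z$ is uniform in $[0,h]^m$, and the two are independent. For each $x$, the point $g(x)$ has density at most $h^{-m}$.

\begin{proposition}\label{P:lifts}
Let $\Gamma\subset[-2,2]^m$ be a polygonal path. Let $\gamma_i$ be the lifts of $u$ along $g\Gamma$, and $L_i$ their lengths. Then $\E\sum_iL_i^2\le C(m,h,\Gamma)$. Moreover, given $\delta'>0$, if $F$ is small in terms of $m,n,h,\Gamma,\delta'$, there is a direction system with
\[
\E\sum_i\omega(\gamma_i)^2\le\delta' .
\]
\end{proposition}

\begin{proof}
Constants may depend on $h$ and $\Gamma$. Write $|\Gamma|$ for the length of $\Gamma$. The first assertion follows from $\sum_iL_i^2\le|\Gamma|\int_{g\Gamma}|Du|^2$.

We need a better bound for functions $f\geq0$ with small support:
\begin{equation}\label{E:xray}
\E\Big(\int_{g\Gamma}f\Big)^2\le C\iint\frac{f(x)f(x')}{|x-x'|^{m-1}}\,dx\,dx'\le C\,|\{f\neq0\}|^{1/m}\int f^2 .
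\end{equation}
For the first inequality it suffices to treat one segment. If $p,p'$ lie on it, then $g(p')-g(p)$ is uniform on a sphere of radius $|p-p'|$, and $g(p)$ has bounded density given $O$. The second inequality follows from $2f(x)f(x')\le f(x)^2+f(x')^2$ and $\int_X|x-x'|^{1-m}dx'\le C|X|^{1/m}$.

Let $\tau,\kappa\in(0,1/100)$. Choose a random system of dyadic cubes in $\R^n$, independent of $g$, such that the grid of each generation is uniformly distributed modulo its side length. A cube $R$ of side $s$ is \emph{heavy} if $\tr A(R)\ge\tau s^2$, and \emph{light} otherwise. Each heavy cube lies in a maximal one. The maximal heavy cubes are disjoint, and the sum of their squared sides is at most $1/\tau$. Their interiors, with the vectors given by Lemma \ref{L:stress}, form our direction system.

To a lift with $L_i>0$ associate the dyadic number $s$ with $\kappa s\le L_i<2\kappa s$, and the cube $R$ of side $s$ containing its initial point. There are three cases.

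\emph{Case 1: the initial point is within $3\sqrt\kappa\,s$ of $\partial R$.}
Given $g$, this has probability at most $C\sqrt\kappa$. Since $\omega(\gamma_i)\le L_i$, these lifts contribute at most $C\sqrt\kappa$ to $\E\sum_i\omega(\gamma_i)^2$. In the remaining two cases $\gamma_i$ stays in $R$, at distance at least $\sqrt\kappa\,s$ from $\partial R$.

\emph{Case 2: $R$ is light.}
For $k\ge0$ let $f_{R,k}(x)^2$, $x\in\Omega$, be the sum of $|Du_i(x)|^2$ over the sheets with
\[
u_i(x)\in R,\qquad2^k\le\frac{2|\Gamma|}{\kappa s}|Du_i(x)|<2^{k+1}.
\]
Lightness gives $|\{f_{R,k}\ne0\}|\le C\tau\kappa^{-2}4^{-k}$. For fixed $k$, a sheet at a point determines at most one pair $(s,R)$. Hence $\sum_R\int f_{R,k}^2\le1$, where the sum includes all generations.

The part of $\gamma_i$ on which $|Du_i|<\kappa s/(2|\Gamma|)$ has length at most $L_i/2$. By Minkowski's inequality, the lifts of this case associated with $R$ satisfy
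\[
\Big(\sum_iL_i^2\Big)^{1/2}\le2\sum_{k\geq0}\int_{g\Gamma}f_{R,k}.
\]
Take the $L^2$ norm in $g$ and the $\ell^2$ norm over light cubes, and apply \eqref{E:xray}. The resulting series in $k$ is geometric, so these lifts contribute at most $C(\tau\kappa^{-2})^{1/m}$.

\emph{Case 3: $R$ is heavy.}
If $R'\supset R$ is the maximal heavy cube, then
\[
\omega(\gamma_i)\le\int|w_{R'}(\gamma_i')|+2\sqrt\kappa\,L_i .
\]
By the Cauchy--Schwarz inequality and \eqref{E:perp}, these lifts contribute at most $C(LF\tau^{-1/2}+1/L+\kappa)$, for any $L\geq1$.

Altogether, for some fixed choice of the dyadic system,
\[
\E\sum_i\omega(\gamma_i)^2\le C\Big(\sqrt\kappa+(\tau\kappa^{-2})^{1/m}+\frac1L+\frac{LF}{\sqrt\tau}\Big).
\]
Choose $\kappa$, $\tau$, $1/L$ and $F$ small, in this order.
\end{proof}

\subsection{Lifts of a random loop have small filling area}

\begin{proposition}\label{P:loops}
Let $\Pi\subset[-2,2]^m$ be a square. For every $\xi\in(0,1)$,
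\[
\E\,\Fill(u_\#g\partial\Pi)\le C(m,n,h)\big(\xi+\xi^{-2m}F^2\big).
\]
\end{proposition}

\begin{proof}
Fix a generic $g$, put $Z=u_\#g\partial\Pi$, and assume $Z\ne0$. We first find balls in which \emph{every} filling of $Z$ has a definite amount of mass.

Let $S_0$ be a filling of least mass, and let $\beta=\beta(n)>0$ be small. At $\|S_0\|$-almost every $y$ the density of $S_0$ is at least one. So there is a largest $r=r(y)>0$ with $\|S_0\|(B_r(y))\ge\beta r^2$. Vitali's lemma gives such points $y_k$, with radii $r_k$, for which the balls $B_{2r_k}(y_k)$ are disjoint and the balls $B_{10r_k}(y_k)$ cover $\|S_0\|$-almost everything. Thus
\begin{equation}\label{E:radii}
\beta\sum_kr_k^2\le\Fill(Z)\le100\beta\sum_kr_k^2 .
\end{equation}

We claim that every integral $S$ with $\partial S=Z$ has $\|S\|(B_{2r_k}(y_k))\ge\beta r_k^2/2$. Otherwise the cycle $S_0-S$ has mass at most $5\beta r_k^2$ in this ball. By slicing, there is $t\in(r_k,2r_k)$ such that its restriction to $B_t(y_k)$ has boundary of mass at most $5\beta r_k$. This boundary has a filling of mass at most $C\beta^2r_k^2$. Replace $S_0$ by $S$ in $B_t(y_k)$, and add that filling. We obtain a filling of $Z$ of mass at most
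\[
\bM(S_0)-\beta r_k^2+\beta r_k^2/2+C\beta^2r_k^2<\bM(S_0),
\]
a contradiction. Let $X=\bigcup_kB_{2r_k}(y_k)$. By the claim, \eqref{E:radii} and \eqref{E:J},
\begin{equation}\label{E:X}
\Fill(Z)\le200\,\|S\|(X)\ \text{ for every filling }S,\qquad J(X)\le CF\sqrt{\Fill(Z)} .
\end{equation}

For $p\in B_\xi\subset\R^m$, let $\mathcal C_p$ consist of the four parallelograms swept out when $g\partial\Pi$ is translated along $[0,p]$. By \eqref{E:push}, for almost every $p$ and with suitable orientations, $u_\#(g\Pi+p)+u_\#\mathcal C_p$ fills $Z$. The set $X$ does not depend on $p$. Averaging \eqref{E:X} over $p$, we find
\[
\Fill(Z)\le C\xi^{-m}J(X)+\frac C{|B_\xi|}\int_{B_\xi}\int_{\mathcal C_p}|Du|^2\,d\cH^2\,dp .
\]
The first term is at most $\frac12\Fill(Z)+C\xi^{-2m}F^2$. The second has expectation at most $C\xi h^{-m}$, since $\mathcal C_p$ has area at most $C\xi$.
\end{proof}

\section{Proof of the decay criterion}\label{S:decay}

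\begin{proof}[Proof of Theorem \ref{T:B}]
After rescaling we may work under Assumption \ref{A:u}, with $F\le C\sqrt\varepsilon$. Let $\rho\in(0,1/6)$. We show that
\begin{equation}\label{E:goal}
\Dir(u,B_\rho)\le C\rho^m
\end{equation}
if $F$ is small in terms of $m,n,\rho$. Here, and throughout this proof, $C$ depends only on $m$ and $n$. The theorem follows with $\rho_0=\rho/(2\bar r)$, for $\rho$ small.

\emph{Step 1: the lattice.}
Fix $h\le\rho^{m+1}$ with $1/h$ an integer, and put $\theta=h^3$ and $u^g=u\circ g$. The shells $N_r=\{r-3h<|x|_\infty<r+3h\}$, $r\in h\Z$, have bounded overlap. We can therefore choose $r_0\in[2\rho,3\rho]$ and $r_1\in[1,2]$ in $h\Z$ with
\begin{equation}\label{E:shell}
\E\,\Dir\big(u,O(N_{r_0}\cup N_{r_1})\big)\le Ch/\rho\le C\rho^m .
\end{equation}
Let $K_j=[-r_j,r_j]^m$, and let $K'$ be the closure of $K_1\setminus K_0$. Let $G$ be the graph of vertices and edges of $h\Z^m$ in $K_1$. Given $h$, there are only finitely many possibilities for $G$. For $K\in\{K_1,K'\}$ define
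\[
X(K)=h^{m-1}\sum_{e\subset K}\int_e|\partial_eu^g|^2,\qquad
Y=\sum_{k=1}^mh^{m-k}\sum_{\dim\Pi=k}\int_\Pi|Du^g|^2 .
\]
Here $\partial_e$ is the derivative along the edge $e$, and $\Pi$ runs over the lattice faces in the layer $\{r_1\le|x|_\infty\le r_1+h\}$.

For fixed $O$, the average of $X(K)$ over $z$ is at most the energy of $u\circ O$ on $K+[0,h]^m$. This set differs from $K+z$ only within the two shells. Similarly, the average of $Y$ is at most $C$ times the energy of $u\circ O$ on $N_{r_1}$. So \eqref{E:shell} gives
\begin{equation}\label{E:XY}
\E X(K)\le\E\Dir(u^g,K)+C\rho^m,\qquad\E Y\le C\rho^m .
\end{equation}

\emph{Step 2: sorting.}
Put $T_x=u^g(x)$. Let $M_e$ be the matching given by the endpoints of the lifts of $u^g$ along $e$. Then
\begin{equation}\label{E:edge}
|M_e|^2\le h\int_e|\partial_eu^g|^2 .
\end{equation}
Fix a lattice path $\Gamma$ in $G$ that traverses every edge. Let $\gamma_i$ be the lifts of $u^g$ along $\Gamma$, with lengths $L_i$. Define a labeling $U$ by letting $U_i(x)$ be the position of $\gamma_i$ at the first visit of $\Gamma$ to $x$.

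The pairs of $U_e$, and those of $M_e$, are the endpoints of subarcs of $\gamma_1,\dots,\gamma_Q$. Thus $|U_e|^2$ and $|M_e|^2$ are at most $\sum_iL_i^2$. For any direction system, the sums of squared widths in Proposition \ref{P:sort} are at most $\sum_i\omega(\gamma_i)^2$. By \eqref{E:thin}, replacing the subarcs by their chords changes the current by a cycle of filling area at most $2\sum_iL_i\omega(\gamma_i)$.

The part of $\Gamma$ between the first visits to the endpoints of $e$ forms a lattice cycle with $e$. This cycle bounds a combination of lattice squares $\Pi\subset K_1$ that depends only on $\Gamma$ and $e$. Hence
\[
\Fill(\q{U_e}-\q{M_e})\le4\sum_iL_i\,\omega(\gamma_i)+C(\Gamma)\sum_\Pi\Fill(u^g_\#\partial\Pi).
\]

By Proposition \ref{P:lifts} and Markov's inequality, there is $E_0=E_0(m,h)$ such that the number of edges times $\sum_iL_i^2$ is at most $E_0$, outside an event of probability at most $\theta/2$. Let $\delta$ be given by Proposition \ref{P:sort}. If $F$ is small enough, Propositions \ref{P:lifts} and \ref{P:loops} provide a direction system and an event $\mathcal S$ of probability at least $1-\theta$ on which $U$ is $\delta$-admissible, \eqref{E:M} holds, and $\Fill(\q{M_e}-u^g_\#e)\le\theta$ for all $e$. For $g\in\mathcal S$, Proposition \ref{P:sort} and \eqref{E:edge} give a labeling $W$ with
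\begin{equation}\label{E:W}
|W_e|^2\le h\int_e|\partial_eu^g|^2+\theta,\qquad\Fill(\q{W_e}-u^g_\#e)\le2\theta .
\end{equation}

Let $f=(f_1,\dots,f_Q):K_1\to\R^{nQ}$ be the multilinear interpolation of $W$. On each cell, a partial derivative of $f$ is a convex combination of the difference quotients on the $2^{m-1}$ edges in that direction, and each weight has mean $2^{1-m}$. Each edge belongs to at most $2^{m-1}$ cells. So Jensen's inequality gives
\begin{equation}\label{E:f}
\int_K|Df|^2\le h^{m-2}\sum_{e\subset K}|W_e|^2\le X(K)+Ch,\qquad K\in\{K_1,K'\}.
\end{equation}

\emph{Step 3: the competitor.}
Let $H:K_1\to\R^{nQ}$ be the harmonic function with the boundary values of $f$. Our competitor equals $\sum_i\q{H_i}$ on $K_1$, and $u^g$ on $\{|x|_\infty\ge r_1+h\}$. It agrees with $u^g$ at all vertices of the layer. On the remaining edges of the layer we set it equal to $u^g$.

On the boundary of each remaining $2$-face $\Pi$ of the layer we now have a loop. It agrees with $u^g$, except that an edge $e\subset\partial K_1$ carries $W_e$. By \eqref{E:push} and \eqref{E:W}, its filling area is at most $C\int_\Pi|Du^g|^2+C\theta$. By Theorem \ref{T:C} and scaling, the loop has an extension to $\Pi$ of energy at most
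\[
C\Big(h\int_{\partial\Pi}|Du^g|^2+\int_\Pi|Du^g|^2+\theta\Big).
\]
On the remaining faces of dimension $k=3,\dots,m$, in this order, we extend $0$-homogeneously from the center. Since $k\ge3$, each extension is in $W^{1,2}$, with energy at most $Ch$ times the energy on the boundary of the face.

The layer has at most $Ch^{1-m}$ cells. Its total energy is therefore at most $CY+C\theta/h$. Put $Y'=C(Y+h)$, with $C$ large enough to cover also the error in \eqref{E:f}. Minimality gives
\begin{equation}\label{E:min}
\Dir(u^g,K_1)\le\int_{K_1}|DH|^2+Y' .
\end{equation}

\emph{Step 4: decay.}
By harmonicity, \eqref{E:f} and \eqref{E:min},
\[
\int_{K_1}|Df-DH|^2=\int_{K_1}|Df|^2-\int_{K_1}|DH|^2\le X(K_1)-\Dir(u^g,K_1)+2Y' .
\]
Since $|DH|^2$ is subharmonic,
\[
\int_{K_0}|DH|^2\le C\rho^m\int_{K_1}|DH|^2\le C\rho^m\big(X(K_1)+Y'\big).
\]
Using \eqref{E:min} and \eqref{E:f} once more, we have
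\begin{align*}
\Dir(u^g,K_1)&\le\int_{K_1}|Df|^2+Y'\\
&\le X(K')+2\int_{K_0}|DH|^2+2\int_{K_1}|Df-DH|^2+2Y' .
\end{align*}
These three estimates show that, for almost every $g\in\mathcal S$,
\[
3\Dir(u^g,K_1)\le X(K')+(2+C\rho^m)X(K_1)+CY' .
\]
For every $g$ the left side is at most $3$ and the right side is nonnegative. We may therefore take expectations, with an additional error $3\theta$. By \eqref{E:XY},
\[
3\,\E\Dir(u^g,K_1)\le\E\Dir(u^g,K')+2\,\E\Dir(u^g,K_1)+C\rho^m .
\]
That is, $\E\Dir(u^g,K_0)\le C\rho^m$. Since $g(K_0)\supset B_\rho$ for every $g$, this proves \eqref{E:goal}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alm} F.~J. Almgren, Jr. \emph{Almgren's big regularity paper}. World Scientific Monograph Series in Mathematics 1, 2000.

\bibitem{BDW} P.~Bouafia, T.~De Pauw, and C.~Wang. Multiple valued maps into a separable Hilbert space that almost minimize their $p$ Dirichlet energy or are squeeze and squash stationary. \emph{Calc. Var. Partial Differential Equations}, 54, 2015.

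\bibitem{Bre} Y.~Brenier. Polar factorization and monotone rearrangement of vector-valued functions. \emph{Comm. Pure Appl. Math.}, 44:375--417, 1991.

\bibitem{Caf} L.~A. Caffarelli. The regularity of mappings with a convex potential. \emph{J. Amer. Math. Soc.}, 5:99--104, 1992.

\bibitem{DMSV} C.~De Lellis, A.~Marchese, E.~Spadaro, and D.~Valtorta. Rectifiability and upper Minkowski bounds for singularities of harmonic $Q$-valued maps. \emph{Comment. Math. Helv.}, 93:737--779, 2018.

\bibitem{DS} C.~De Lellis and E.~Spadaro. $Q$-valued functions revisited. \emph{Mem. Amer. Math. Soc.}, 211(991), 2011.

\bibitem{DGPR} G.~De Philippis, L.~Gennaioli, A.~Pigati, and F.~Rindler. Scale-invariant bounds on thin sets for measures satisfying a first-order PDE and the anisotropic Michael--Simon inequality. arXiv:2609.34573, 2026.

\bibitem{DP} G.~De Philippis and A.~Pigati. Michael--Simon inequality for anisotropic energies close to the area via multilinear Kakeya-type bounds. arXiv:2601.10647, 2026.

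\bibitem{EL} P.~Erd\H{o}s and L.~Lov\'asz. Problems and results on $3$-chromatic hypergraphs and some related questions. In \emph{Infinite and finite sets}, pages 609--627. North-Holland, 1975.

\bibitem{Fed} H.~Federer. \emph{Geometric measure theory}. Springer, 1969.

\bibitem{FT} B.~Firester and R.~Tsiamis. The anisotropic Michael--Simon inequality for surfaces in every codimension. arXiv:2608.31168, 2026.

\bibitem{HL} R.~Hardt and F.-H. Lin. Mappings minimizing the $L^p$ norm of the gradient. \emph{Comm. Pure Appl. Math.}, 40:555--588, 1987.

\bibitem{Hir} J.~Hirsch. Boundary regularity of Dirichlet minimizing $Q$-valued functions. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)}, 16:1353--1407, 2016.

\bibitem{HS} J.~Hirsch and L.~Spolaor. Interior regularity for two-dimensional stationary $Q$-valued maps. \emph{Arch. Ration. Mech. Anal.}, 248, 2024.

\bibitem{Lee} S.~Lee. Interior regularity for Dir-stationary multi-valued maps. arXiv:2612.14962, 2026.

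\bibitem{Lin} C.-C. Lin. Interior continuity of two-dimensional weakly stationary-harmonic multiple-valued functions. \emph{J. Geom. Anal.}, 24, 2014.

\bibitem{Luc} S.~Luckhaus. Partial H\"older continuity for minima of certain energies among maps into a Riemannian manifold. \emph{Indiana Univ. Math. J.}, 37:349--367, 1988.

\bibitem{Nit} J.~C.~C. Nitsche. Elementary proof of Bernstein's theorem on minimal surfaces. \emph{Ann. of Math. (2)}, 66:543--544, 1957.

\bibitem{Ser} D.~Serre. Divergence-free positive symmetric tensors and fluid dynamics. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 35:1209--1234, 2018.

\bibitem{Spa} E.~Spadaro. Complex varieties and higher integrability of Dir-minimizing $Q$-valued functions. \emph{Manuscripta Math.}, 132:415--429, 2010.

\bibitem{Wen} S.~Wenger. A short proof of Gromov's filling inequality. \emph{Proc. Amer. Math. Soc.}, 136:2937--2941, 2008.

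\end{thebibliography}
\end{document}
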